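\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\It}{\mathcal{E}}
\newcommand{\origin}{\mathbf{o}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Limit theorems of Lindeberg type for iterated Fr\'echet means, and martingales in spaces of curvature bounded above}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem of Lindeberg type for iterated Fr\'echet means of functions of independent, non-identically distributed random vectors. The functions may take values in any complete CAT(0) space, or in any ball of radius less than $\pi/2$ in a complete CAT(1) space. No smoothness, local compactness or lower curvature bound is assumed. It follows that every integrable functional of Brownian motion with values in such a space is the terminal value of a canonical continuous martingale, which is the limit of iterated conditional Fr\'echet means along every sequence of partitions of vanishing mesh. For CAT(0) targets the resulting nonlinear heat semigroup is the harmonic map flow of Jost and Mayer. The main tool, a lower bound for variances along orbits of isometric group actions, is treated in a separate section.
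\end{abstract}

\section{Introduction}

The Fr\'echet mean of a random point of a metric space minimizes the expected squared distance to that point. It has two uses. In statistics it is a measure of location, computed once from a sample. In probability it replaces conditional expectation, and is computed repeatedly, backwards through a filtration, to build martingales and hence harmonic maps. Kendall and Le (2011) recall that the second use is what drew probabilists to the subject, and they prove limit theorems of Lindeberg type for the first. That statistical theory now reaches cut loci (Hotz, Le and Wood, 2024), non-standard rates (Nakabayashi, 2026) and stratified spaces (Mattingly, Miller and Tran, 2023), and its Euclidean ingredient has sharp quantitative forms (Ling, 2026; Zhilova, 2026). Here we prove the Lindeberg theorem required by the second use, in spaces with arbitrary singularities.

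The obstacle is that Fr\'echet means have no tower property, so an iterated mean depends on the stages at which information is revealed. On a manifold the discrepancy at one stage is cubic in the spread of the distribution, and the discrepancies sum to zero as the stages are refined. Martingales with prescribed terminal values were constructed on regular geodesic balls by Kendall (1990), and Picard (1994) obtained them as limits of iterated means. In a singular space the discrepancy can be of \emph{first} order. Let $Y$ occupy the three tips of a tripod with probabilities $\frac12,\frac14,\frac14$. Its mean is the vertex. If one learns first whether $Y$ is at the first tip, then the iterated mean is the midpoint of the first leg, however short the legs are. Estimating stage by stage therefore gives nothing.

For CAT(0) spaces the discrete-time theory is due to Sturm (2002). In continuous time, Sturm (2005) defined a nonlinear heat semigroup by iterating means along a sequence of time steps extracted by compactness. Christiansen and Sturm (2008) defined martingales as limits of iterated means, characterized them through quadratic variation, and obtained existence when the curvature is also bounded below. Picard (2005) treated trees. To our knowledge these works leave open, even for the Brownian filtration, whether iterated means in a general CAT(0) space converge, whether the limit is independent of the partitions, and whether random walks give the same limit as Brownian motion.

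We answer all three questions affirmatively, both for CAT(0) spaces and for the CAT(1) analogues of regular geodesic balls. Section \ref{sec:basic} fixes notation. Section \ref{sec:compare} bounds the distance between two iterated means by the excess of their coarse over their fine quadratic variation. Section \ref{sec:orbit} proves the geometric estimate (Theorem \ref{thm:orbit}) which makes this excess small. Section \ref{sec:clt} contains the central limit theorem (Theorem \ref{thm:clt}), together with a central approximation theorem in the sense of Kendall and Le. Section \ref{sec:mart} constructs the martingales (Theorem \ref{thm:mart}) and gives an invariance principle. Section \ref{sec:harm} identifies the limits with the harmonic map flow (Theorem \ref{thm:flow}) and closes with some special cases.

Several ideas are borrowed. Comparing martingales by the quadrilateral inequality follows Christiansen and Sturm (2008). The subadditivity and parallelogram arguments of Lemma \ref{lem:gauge} are those of Korevaar and Schoen (1993). Mollification by centres of mass goes back to Karcher (1977). Stability in positive curvature rests on the convex function of Kendall (1991), as extended to CAT(1) spaces by Yokota (2016).

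Independence of the increments is used throughout. We do not settle the corresponding question for arbitrary filtrations.

\section{Basic theory and notation}\label{sec:basic}

The target $\X$ is a separable metric space of one of two kinds:
\begin{description}
\item[(H)] a Hadamard space, that is, a complete CAT(0) space;
\item[(R)] a closed ball of radius less than $\pi/2$ in a complete CAT(1) space.
\end{description}
Separability costs nothing for separably valued random variables, since one may pass to a closed convex hull. Fix $\origin\in\X$, the centre in case (R). A random point $Y$ is \emph{integrable} if $\E\dist(\origin,Y)<\infty$. Its \emph{Fr\'echet mean} $b(Y)$ minimizes $x\mapsto\E[\dist(x,Y)^2-\dist(\origin,Y)^2]$ over $\X$.

We use three standard inequalities for Hadamard spaces (Sturm, 2003). If $\gamma$ lies a fraction $\lambda$ of the way from $x$ to $y$, and $Y$ is square-integrable, then for all $w$ and $x_1,\dots,x_4$, with $x_5=x_1$,
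\begin{gather}
\dist(w,\gamma)^2\le(1-\lambda)\dist(w,x)^2+\lambda\dist(w,y)^2-\lambda(1-\lambda)\dist(x,y)^2,\label{eq:cn}\\
\dist(x_1,x_3)^2+\dist(x_2,x_4)^2\le\sum_{i=1}^4\dist(x_i,x_{i+1})^2,\label{eq:quad}\\
\dist(b(Y),w)^2+\E\dist(b(Y),Y)^2\le\E\dist(Y,w)^2.\label{eq:var}
\end{gather}
In both cases (H) and (R) the mean exists and is unique, and $\varphi(b(Y))\le\E\varphi(Y)$ for convex Lipschitz $\varphi$. Moreover there are constants $c,\alpha\ge1$ and a continuous function $\Psi$ with $c^{-1}\dist^\alpha\le\Psi\le c\dist^\alpha$ such that, for any joint law,
\begin{equation}\label{eq:psi}
\Psi(b(Y),b(Y'))\le\E\Psi(Y,Y').
\end{equation}
In case (H) take $\Psi=\dist$ (Sturm, 2003). In case (R) take Kendall's function
\[
\Psi(x,y)=\left(\frac{1-\cos\dist(x,y)}{\cos\dist(x,\origin)\cos\dist(y,\origin)-c_0^2}\right)^{\nu+1},
\]
with $c_0>0$ less than the cosine of the radius and $\nu$ large; see Yokota (2016), in particular Proposition 24.

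Given $\sigma$-fields $\mathcal G_0\subseteq\dots\subseteq\mathcal G_m$ and an integrable $\mathcal G_m$-measurable $Y$, the \emph{iterated Fr\'echet means} of $Y$ are defined by setting $X_m=Y$ and letting $X_{i-1}$ be the mean of the conditional law of $X_i$ given $\mathcal G_{i-1}$. If $X'$ arises from $Y'$ in the same way, then \eqref{eq:psi} shows that
\begin{equation}\label{eq:sub}
\Psi(X_i,X_i')\text{ is a submartingale.}
\end{equation}

A \emph{row} is a finite sequence $\xi=(\xi_1,\dots,\xi_m)$ of independent, centred, square-integrable random vectors in $\R^k$. For bounded continuous $f:\R^k\to\X$ put
\[
P_{\xi_i}f(x)=b\big(f(x+\xi_i)\big),\qquad \It_\xi f=P_{\xi_1}\cdots P_{\xi_m}f.
\]
Thus $\It_\xi f(x)$ is the iterated mean of $f(x+\xi_1+\dots+\xi_m)$ when the summands are revealed in order. For $\X=\R$ it is the ordinary expectation. By \eqref{eq:sub},
\begin{equation}\label{eq:lip}
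\Lip(\It_\xi f)\le c^{2/\alpha}\Lip(f)\qquad\text{for every row }\xi.
\end{equation}

A sequence of rows $\xi^n=(\xi^n_1,\dots,\xi^n_{m_n})$ is a \emph{Lindeberg array} if
\[
\sup_n\sum_i\E|\xi^n_i|^2<\infty,\qquad\sum_i\E\big[|\xi^n_i|^2\,;\,|\xi^n_i|>\varepsilon\big]\to0\quad\text{for each }\varepsilon>0.
\]
In that case $\max_i\E|\xi^n_i|^2\to0$ and $\sum_i\E[1\wedge|\xi_i^n|^3]\to0$. Let $A$ be a continuous matrix-valued function on $[0,1]$ with $A(0)=0$. The array has \emph{profile} $A$ if there are times $0\le t^n_1\le\dots\le t^n_{m_n}\le1$ such that
\[
\sum_{i:\,t^n_i\le t}\Cov(\xi^n_i)\to A(t)\qquad\text{for each }t.
\]
The matrices $A(t)$ may be singular.

Most of the work concerns maps which are Lipschitz and periodic with respect to a cubic lattice. These are plentiful enough.

\begin{lemma}\label{lem:dense}
Let $Y$ be an integrable $\X$-valued function of a random vector $Z$, and let $\varepsilon>0$. Then $\E\Psi(Y,f(Z))<\varepsilon$ for some periodic Lipschitz $f$. If $Y$ is instead a function of a Brownian path $W$, the same holds with $Z=(W_{s_1},\dots,W_{s_l})$ for suitable times $s_j$.
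\end{lemma}

\begin{proof}
By separability and regularity of measures, $Y$ is approximated in $L^\alpha$ by variables equal to $y_j$ on $\{Z\in K_j\}$ and to $\origin$ elsewhere, for finitely many disjoint compact sets $K_j$. For $x$ within a small distance $\eta$ of $K_j$, let $f(x)$ lie a fraction $1-\dist(x,K_j)/\eta$ of the way from $\origin$ to $y_j$. Put $f=\origin$ elsewhere in a large cube, and extend periodically. Now let $\eta\to0$ and let the cube grow.
\end{proof}

\section{Comparison of iterated Fr\'echet means}\label{sec:compare}

To handle both cases together we place $\X$ in a Hadamard space $(\widehat\X,\rho)$. In case (H) this is $\X$ itself. In case (R) it is the Euclidean cone over $\X$, which is CAT(0) by Berestovskii's theorem (Bridson and Haefliger, 1999, II.3.14). Here $\X$ is the unit sphere of the cone, so on $\X$ we have $\rho^2=2-2\cos\dist$ and $\rho\le\dist\le\frac\pi2\rho$.

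Fix a period lattice, with quotient torus $\mathbb T$. Let $H=L^2(\mathbb T;\widehat\X)$, with the metric $D$ obtained by averaging $\rho^2$ over $\mathbb T$. This is again a Hadamard space (Korevaar and Schoen, 1993), and $\R^k$ acts on it isometrically by $\tau_zu=u(\cdot+z)$.

Fix a periodic Lipschitz map $f$. Choose $L\ge1$ exceeding the bound in \eqref{eq:lip}, and set $K=9(L+\pi)^3$.

\begin{lemma}\label{lem:step}
Let $u:\mathbb T\to\X$ be $L$-Lipschitz, and let $\zeta$ be a random vector with $s=\E|\zeta|^2<\infty$. Then $\E D(P_\zeta u,\tau_\zeta u)^2\le L^2s$, and for every $\X$-valued $w\in H$,
\[
(1-Ks)D(P_\zeta u,w)^2+\E D(P_\zeta u,\tau_\zeta u)^2\le\E D(\tau_\zeta u,w)^2+K\,\E[1\wedge|\zeta|^3].
\]
\end{lemma}

\begin{proof}
Fix $x$, and write $Y=u(x+\zeta)$, $b=b(Y)$, $R=\dist(b,Y)$ and $p=w(x)$. Minimality of $b$ gives $\E R^2\le\E\dist(u(x),Y)^2\le L^2s$, and hence the first assertion. In case (H) the second follows from \eqref{eq:var}.

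In case (R) let $\theta$ be the angle at $b$ between $p$ and $Y$. The first variation formula (Bridson and Haefliger, 1999, II.3.6) and minimality of $b$ give $\E[R\cos\theta]\le0$. The CAT(1) law of cosines reads
\[
\cos\dist(Y,p)\le\cos R\cos\dist(b,p)+\sin R\sin\dist(b,p)\cos\theta.
\]
(This is automatic if the perimeter is at least $2\pi$.) Take expectations and use $|\sin R-R|\le R^3/6$ to obtain
\[
\rho(b,p)^2+\E\rho(b,Y)^2\le\E\rho(Y,p)^2+\tfrac12\rho(b,p)^2\,\E\rho(b,Y)^2+\tfrac13\E R^3.
\]
Since $\dist(b,u(x))\le2(\E\dist(u(x),Y)^2)^{1/2}$, Minkowski's inequality gives
\[
\E R^3\le27\,\E\dist(u(x),Y)^3\le27\,\E[\pi^3\wedge L^3|\zeta|^3].
\]
Now average over $x$.
\end{proof}

Given a row $\xi$, put $u_m=f$ and $u_{i-1}=P_{\xi_i}u_i$. To a block $I=(a,e]$ of consecutive indices associate
\begin{gather*}
S_I=\sum_{i\in I}\xi_i,\qquad s_I=\E|S_I|^2,\qquad\beta_I=\sum_{i\in I}\E[1\wedge|\xi_i|^3],\\
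Q_I=\sum_{i\in I}\E D(u_{i-1},\tau_{\xi_i}u_i)^2,\qquad V_I=\E D(u_a,\tau_{S_I}u_e)^2.
\end{gather*}
Thus $Q_I$ and $V_I$ are the fine and coarse quadratic variations over the block. The \emph{defect} of the block is
\[
\Delta_I=(1+2Ks_I)V_I-Q_I+2K\beta_I.
\]
A block with one element has $V_I=Q_I\le L^2s_I$, and so
\begin{equation}\label{eq:single}
\Delta_I\le2KL^2s_I^2+2K\beta_I.
\end{equation}

\begin{lemma}\label{lem:compare}
Suppose that $s=s_I\le1/(4K)$. Then for every $\X$-valued $w\in H$,
\begin{equation}\label{eq:block}
D(u_a,w)^2+Q_I\le(1+2Ks)\,\E D(\tau_{S_I}u_e,w)^2+2K\beta_I.
\end{equation}
Let $(v_i)$ be a second such sequence of $L$-Lipschitz maps, and let $I'=(a',e']$ be a block of its row whose sum has the same law as $S_I$. Then
\begin{equation}\label{eq:compare}
D(u_a,v_{a'})^2\le\exp(6Ks)\,D(u_e,v_{e'})^2+2(\Delta_I+\Delta_{I'}).
\end{equation}
\end{lemma}

\begin{proof}
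Put $y_i=\E D(\tau_{S_{(a,i]}}u_i,w)^2$. Apply Lemma \ref{lem:step} to the independent translate $\tau_{-S_{(a,i-1]}}w$. This gives
\[
y_{i-1}+Q_{\{i\}}\le y_i+Ks_{\{i\}}y_{i-1}+K\beta_{\{i\}}.
\]
Summing from any index up to $e$ shows that $\max_iy_i\le2(y_e+K\beta_I)$. Summing over the whole block then gives \eqref{eq:block}.

Now add \eqref{eq:block} for $u$, with $w=v_{a'}$, to \eqref{eq:block} for $v$, with $w=u_a$. The two distances on the right are the diagonals of the quadrilateral $u_a,\tau_Su_e,\tau_Sv_{e'},v_{a'}$, where $S=S_I$. Hence \eqref{eq:quad} gives
\[
(1-2Ks)D(u_a,v_{a'})^2\le(1+2Ks)D(u_e,v_{e'})^2+\Delta_I+\Delta_{I'}.
\]
The defects are non-negative, as one sees by taking $w=u_a$ in \eqref{eq:block}. Since $2Ks\le\frac12$, inequality \eqref{eq:compare} follows.
\end{proof}

For $p\in H$ write $\ell_p(z)=D(p,\tau_zp)$. Apply \eqref{eq:compare} one step at a time, with $v_i=\tau_zu_i$, and use \eqref{eq:single}. For a Lindeberg array this gives, uniformly in $z$ and in $i\le j$,
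\begin{equation}\label{eq:mono}
\ell_{u_i}(z)^2\le\exp\big(6Ks_{(i,j]}\big)\,\ell_{u_j}(z)^2+o(1)\qquad(n\to\infty).
\end{equation}

\section{Interlude on orbits in Hadamard spaces}\label{sec:orbit}

We must show that $V_I$ is not much larger than $Q_I$, and so we need a lower bound for variances, with the right constant. Pairwise distances cannot supply it directly. Three equally likely points at mutual distance $1$ have variance $\frac13$ in the plane but only $\frac14$ in a tripod. Moreover the maps $u_i$ change with $n$, and we have no information about their behaviour at the scale of a single step. The remedy is to straighten the orbit by a contraction.

In this section $(H,D)$ is any Hadamard space on which $\R^k$ acts by isometries $\tau_z$, with continuous orbits, and $L\ge1$ is fixed. Call $p\in H$ \emph{regular} if $\ell_p(z)\le L|z|$ for all $z$. A \emph{gauge} is an even subadditive function $\ell$ on $\R^k$ such that $0\le\ell(z)\le L|z|$ and
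\begin{equation}\label{eq:par}
\ell(y+z)^2+\ell(y-z)^2\le2\ell(y)^2+2\ell(z)^2.
\end{equation}
If $p$ is regular then $\ell_p$ is a gauge, by \eqref{eq:quad} applied to $p,\tau_yp,\tau_{y+z}p,\tau_zp$. Gauges are $L$-Lipschitz, so every sequence of gauges has a subsequence converging locally uniformly to a gauge.

\begin{lemma}\label{lem:gauge}
For a gauge $\ell$, the limit $g_\ell(z)=\lim_{s\downarrow0}\ell(sz)^2/s^2$ exists uniformly on the unit sphere. It is a quadratic form, and $\ell(z)^2\le g_\ell(z)\le L^2|z|^2$.
\end{lemma}

\begin{proof}
Subadditivity gives $\ell(tz)\le\lfloor t/s\rfloor\ell(sz)+Ls|z|$. Thus
\begin{equation}\label{eq:subadd}
\frac{\ell(sz)}s\ge\frac{\ell(tz)}t-\frac{Ls|z|}t\qquad(0<s\le t).
\end{equation}
So $\ell(sz)/s$ converges to its supremum, and the convergence is uniform on the sphere by equicontinuity. The limit is a seminorm satisfying \eqref{eq:par}. Replacing $(y,z)$ by $(y+z,y-z)$ gives the reverse inequality, so the parallelogram law holds.
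\end{proof}

\begin{lemma}\label{lem:straight}
Let $p_n$ be regular, with $\ell_{p_n}\to\ell$, and let $\eta>0$. There are $r>0$ and a $1$-Lipschitz map $\Pi:H\to H$ commuting with the action such that, for all large $n$,
\begin{equation}\label{eq:flat}
\big|\ell_{\Pi p_n}(z)^2-g_\ell(z)\big|\le\eta^2|z|^2\qquad\text{whenever }|z|\le2r.
\end{equation}
\end{lemma}

\begin{proof}
Write $\|z\|=g_\ell(z)^{1/2}$ and fix $\delta\in(0,1)$. Choose a finite $\delta$-net $F$ of the unit sphere. Choose $t>0$ such that $\ell(tv)\ge t(\|v\|-\delta)$ for all unit vectors $v$, and put $\kappa=\delta t/(2L|F|)$.

For $v\in F$ let $\Pi_vp$ be the Fr\'echet mean in $H$ of $\tau_{Uv}p$, where $U$ is uniform on $[0,\kappa]$. By \eqref{eq:psi} with $\Psi=D$, the map $\Pi_v$ is $1$-Lipschitz and moves regular points by at most $L\kappa$. It commutes with the action, so $\ell_{\Pi_vp}\le\ell_p$. For $0\le s\le\kappa$, couple the uniform laws on $[0,\kappa]$ and $[s,s+\kappa]$ by moving $[0,s]$ onto $[\kappa,\kappa+s]$. This shows that
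\[
\ell_{\Pi_vp}(sv)\le(s/\kappa)\,\ell_p(\kappa v).
\]
Let $\Pi$ be the composition of the maps $\Pi_v$, in any order. The last bound then holds with $\Pi$ in place of $\Pi_v$, for every $v\in F$. Also $D(p,\Pi p)\le\delta t/2$ for regular $p$.

Take $n$ so large that $|\ell_{p_n}-\ell|\le\delta\kappa$ on the ball of radius $t$. Let $v$ be any unit vector and let $0<s\le\kappa$. Passing to the nearest point of $F$ gives
\[
\ell_{\Pi p_n}(sv)/s\le\|v\|+(1+2L)\delta.
\]
On the other hand $\ell_{\Pi p_n}(tv)\ge\ell_{p_n}(tv)-\delta t\ge t(\|v\|-3\delta)$, so \eqref{eq:subadd} gives
\[
\ell_{\Pi p_n}(sv)/s\ge\|v\|-4\delta.
\]
The lemma follows with $r=\kappa/2$, if $\delta$ is small enough in terms of $\eta$ and $L$.
\end{proof}

\begin{theorem}[Variance along orbits]\label{thm:orbit}
Let $\ell$ be a gauge and let $0<\varepsilon\le1$. There is $r>0$ with the following property. If $p$ is regular and $\ell_p^2\ge\ell^2-r$ on the unit ball, then for every $w\in H$ and every centred square-integrable random vector $\zeta$,
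\begin{equation}\label{eq:orbit}
\E D(w,\tau_\zeta p)^2\ge\E g_\ell(\zeta)-\varepsilon\,\E|\zeta|^2-11L^2\,\E\big[|\zeta|^2\,;\,|\zeta|>r\big].
\end{equation}
\end{theorem}

\begin{proof}
Suppose not, and let $p_n$ be a counterexample for $r=1/n$. Along a subsequence $\ell_{p_n}$ converges to a gauge $\ell'$, and $g=g_{\ell'}\ge g_\ell$. Apply Lemma \ref{lem:straight} to this subsequence, with $\eta=\varepsilon/(kL^2+3)$. We have $D(w,\tau_zp_n)\ge D(\Pi w,\tau_z\Pi p_n)$, and eventually $1/n\le r$. So it is enough to prove \eqref{eq:orbit}, with $g$ in place of $g_\ell$, for a regular point $p$ satisfying $|\ell_p(z)^2-g(z)|\le\eta^2|z|^2$ for $|z|\le2r$.

First take $y,z$ in the closed ball of radius $r$, and let $\lambda\in[0,1]$. Put
\[
m=(1-\lambda)y+\lambda z,\qquad v=\lambda(1-\lambda)|y-z|^2.
\]
Let $\gamma$ lie a fraction $\lambda$ of the way from $\tau_yp$ to $\tau_zp$. Inequality \eqref{eq:cn}, applied at $\tau_mp$, gives $D(\tau_mp,\gamma)^2\le2\eta^2v$, because the terms in $g$ cancel. Hence
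\[
D(w,\gamma)^2\ge(1-\eta)D(w,\tau_mp)^2-2\eta v.
\]
Applying \eqref{eq:cn} again, now at $w$, we find
\begin{multline}\label{eq:two}
(1-\lambda)D(w,\tau_yp)^2+\lambda D(w,\tau_zp)^2\\
\ge(1-\eta)D(w,\tau_mp)^2+\lambda(1-\lambda)g(y-z)-3\eta v.
\end{multline}

Next let $Z$ be centred, and take at most $k+1$ values in the ball. Ask in turn whether $Z$ equals each of these values. This exhibits $Z$ as the end of a $k$-step martingale in the ball, started at $0$, each of whose steps has at most two outcomes. Use \eqref{eq:two} at each step, together with the orthogonality of martingale increments, to obtain
\[
\E D(w,\tau_Zp)^2\ge(1-\eta)^k\,\E g(Z)-3\eta\,\E|Z|^2\ge\E g(Z)-\varepsilon\,\E|Z|^2.
\]
Put $\psi(z)=D(w,\tau_zp)^2-g(z)+\varepsilon|z|^2$. By Carath\'eodory's theorem, the convex envelope of $\psi$ on the ball is non-negative at $0$. So there is $a\in\R^k$ with $\psi(z)\ge\langle a,z\rangle$ for $|z|\le r$.

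Finally consider a general $\zeta$. If $\E|\zeta|^2>4r^2$, then $\E[|\zeta|^2;|\zeta|>r]\ge\frac34\E|\zeta|^2$, and the right side of \eqref{eq:orbit} is negative. Otherwise we may take $w$ to be the Fr\'echet mean of $\tau_\zeta p$, since this minimizes the left side. Then $D(w,p)\le2Lr$. Hence $\psi\le10L^2r^2$ on the ball, and so $|a|\le10L^2r$. It follows that $\psi(z)-\langle a,z\rangle\ge-11L^2|z|^2$ for $|z|>r$. Taking expectations, and using $\E\zeta=0$, gives \eqref{eq:orbit}.
\end{proof}

\section{Central limit theory for iterated Fr\'echet means}\label{sec:clt}

We return to the setting of Section \ref{sec:compare}. The next lemma is an approximate tower property: the steps of a Lindeberg array can be merged into a bounded number of blocks at small cost.

\begin{lemma}\label{lem:coarse}
Let $\xi^n$ be a Lindeberg array whose rows have total variance at most $T$. Cut each row into $M$ consecutive blocks $I_1,\dots,I_M$. Suppose that $\Cov(S_{I_j})\to A_j$, and that $h=\max_j\tr A_j<1/(4K)$. Let $\bar\xi^n$ be the row of block sums. Then
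\[
\limsup_{n\to\infty}D\big(\It_{\xi^n}f,\It_{\bar\xi^n}f\big)^2\le C\sqrt h,
\]
where $C$ depends only on $k$, $L$ and $T$.
\end{lemma}

\begin{proof}
Write $I_j=(a_{j-1},a_j]$ and $s_j=\tr A_j$. Pass to a subsequence which realizes the upper limit, and along which each $\ell_{u_{a_j}}$ converges to a gauge $\ell_j$. By periodicity the convergence is uniform on $\R^k$. Identify $g_j=g_{\ell_j}$ with its matrix.

By \eqref{eq:mono} the matrices $G_j=g_j-\exp(-6Ks_j)g_{j-1}$ are positive semidefinite. Their traces almost telescope, since $\tr g_j\le kL^2$. Thus the numbers $\delta_j=\tr(G_jA_j)\ge0$ satisfy
\begin{equation}\label{eq:tele}
\sum_j\delta_j\le h\sum_j\tr G_j\le hkL^2(1+6KT).
\end{equation}

Put $\gamma_j=\tr(g_jA_j)\le L^2s_j$. By \eqref{eq:mono} again, $\ell_{u_i}^2\ge\exp(-6Ks_j)\ell_{j-1}^2-o(1)$ uniformly over $i\in I_j$. Apply Theorem \ref{thm:orbit} with the gauge $\exp(-3Ks_j)\ell_{j-1}$, and with $p=u_i$, $w=u_{i-1}$ and $\zeta=\xi^n_i$. Sum over $i\in I_j$. The Lindeberg condition removes the last term of \eqref{eq:orbit}, and $\varepsilon$ is arbitrary, so
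\begin{equation}\label{eq:Q}
\liminf_nQ_{I_j}\ge\exp(-6Ks_j)\tr(g_{j-1}A_j)=\gamma_j-\delta_j.
\end{equation}
In the other direction, $\ell_j^2\le g_j$ gives
\begin{equation}\label{eq:e}
\limsup_n\E D\big(u_{a_j},\tau_{S_{I_j}}u_{a_j}\big)^2\le\gamma_j.
\end{equation}
Now take $w=u_{a_j}$ in \eqref{eq:block}. Since $\beta_{I_j}\to0$, inequalities \eqref{eq:Q} and \eqref{eq:e} yield
\[
\limsup_nD(u_{a_{j-1}},u_{a_j})^2\le\theta_j:=\delta_j+2KL^2s_j^2.
\]
By Minkowski's inequality, $\limsup_nV_{I_j}\le(\sqrt{\gamma_j}+\sqrt{\theta_j})^2$. Therefore
\[
\limsup_n\Delta_{I_j}\le3\theta_j+3L\sqrt{s_j\theta_j}.
\]
We have $\sum_j\theta_j\le Ch$ by \eqref{eq:tele}. By the Cauchy--Schwarz inequality, these bounds on the defects sum to at most $C\sqrt h$.

In the row $\bar\xi^n$ each block is a single step. By the classical Lindeberg theorem $S_{I_j}$ converges in law to $N(0,A_j)$, so $\limsup_n\E[1\wedge|S_{I_j}|^3]\le3s_j^{3/2}$. By \eqref{eq:single}, the defects of this row also sum to at most $C\sqrt h$ in the limit. Both iterations start from $f$, so $M$ applications of \eqref{eq:compare} finish the proof.
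\end{proof}

\begin{theorem}[Lindeberg theorem for iterated Fr\'echet means]\label{thm:clt}
Let $\X$ be of type (H) or (R), and let $\xi^n$ be a Lindeberg array in $\R^k$ with profile $A$. For every bounded continuous $f:\R^k\to\X$ and every $x$, the limit
\[
\It_Af(x)=\lim_{n\to\infty}\It_{\xi^n}f(x)
\]
exists, and it depends on the array only through $A$. If $f$ is periodic and Lipschitz, the convergence is uniform in $x$.
\end{theorem}

\begin{proof}
Suppose first that $f$ is periodic and Lipschitz. Cut $[0,1]$ into $M$ equal intervals, and cut each row into blocks according to the times $t^n_i$. The block covariances converge to $A_j=A(j/M)-A((j-1)/M)$. Let $Z^M$ be a row of Gaussian vectors with these covariances.

The block sums converge in law to the entries of $Z^M$. Couple them, independently for different blocks, so that the convergence is almost sure. Then \eqref{eq:sub} shows that $\It_{\bar\xi^n}f\to\It_{Z^M}f$ uniformly. By Lemma \ref{lem:coarse}, for large $M$,
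\[
\limsup_nD\big(\It_{\xi^n}f,\It_{Z^M}f\big)^2\le C\Big(\max_j\tr A_j\Big)^{1/2}.
\]
The right side tends to $0$ as $M\to\infty$, because $A$ is continuous. So $\It_{\xi^n}f$ is a Cauchy sequence in $H$. Its limit is $\lim_M\It_{Z^M}f$, which involves only $A$ and $f$. All these maps are $L$-Lipschitz on the compact space $\mathbb T$, so the convergence is uniform.

For general $f$, let $Z\sim N(0,A(1))$. By Lemma \ref{lem:dense} there is a periodic Lipschitz $f'$ with $\E\Psi(f(x+Z),f'(x+Z))<\varepsilon$. The row sums converge in law to $Z$, so \eqref{eq:sub} gives
\[
\limsup_n\Psi\big(\It_{\xi^n}f(x),\It_{\xi^n}f'(x)\big)\le\varepsilon
\]
for every Lindeberg array with profile $A$. Since $\X$ is complete, the theorem follows.
\end{proof}

Kendall and Le (2011) normalize by the trace of the covariance, and do not require the covariance to converge. The same freedom is available here.

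\begin{corollary}[Central approximation]\label{cor:approx}
Let $\xi^n$ be a Lindeberg array with $\sum_i\E|\xi_i^n|^2=1$. Let $Z^n$ be the Gaussian row with the same covariance matrices as $\xi^n$. Then for every bounded continuous $f:\R^k\to\X$ and every $x$,
\[
\dist\big(\It_{\xi^n}f(x),\It_{Z^n}f(x)\big)\to0.
\]
\end{corollary}

\begin{proof}
The rows $Z^n$ form a Lindeberg array, since $\E|Z_i^n|^4\le3(\E|\xi_i^n|^2)^2$. Put $t^n_i=\sum_{j\le i}\E|\xi^n_j|^2$. The covariance accumulated between times $s$ and $t$ has trace at most $t-s+o(1)$. So every subsequence has a further subsequence along which the two arrays have a common profile, and Theorem \ref{thm:clt} applies.
\end{proof}

\begin{remark}
For $\X=\R$ this is the central approximation theorem of Kendall and Le, expressed through test functions. Their Feller converse shows that the Lindeberg condition cannot be weakened for normalized sums of asymptotically negligible terms.
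\end{remark}

\section{Martingales with prescribed terminal value}\label{sec:mart}

Let $W$ be a standard Brownian motion in $\R^k$, with completed natural filtration $(\mathcal F_t)$. Let $Y$ be an integrable $\mathcal F_1$-measurable random point of $\X$. For a partition $\pi$ of $[0,1]$, let $(X^\pi_t)_{t\in\pi}$ be the iterated Fr\'echet means of $Y$ along $(\mathcal F_t)_{t\in\pi}$.

\begin{theorem}\label{thm:mart}
Let $\X$ be of type (H) or (R). There is a unique continuous adapted process $X$, with $X_1=Y$, such that
\[
\max_{t\in\pi}\dist(X^\pi_t,X_t)\to0\quad\text{in probability, as the mesh of $\pi$ tends to }0.
\]
For each $t$, the iterated means of $X_t$ converge in the same sense to the restriction of $X$ to $[0,t]$. If $X'$ corresponds to $Y'$, then $\Psi(X,X')$ is a submartingale. So is $\varphi(X)$, for every convex Lipschitz $\varphi:\X\to\R$.
\end{theorem}

We call $X$ the \emph{martingale with terminal value $Y$}. Any finite time interval may replace $[0,1]$.

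\begin{proof}
Suppose first that $Y=f(\widetilde W_1)$, where $f$ is periodic and Lipschitz and
\[
\widetilde W_t=(W_{t\wedge s_1},\dots,W_{t\wedge s_l}).
\]
The process $\widetilde W$ has independent Gaussian increments. Hence $X^\pi_t=u^\pi_t(\widetilde W_t)$, where $u^\pi_t=\It_\xi f$ and $\xi$ is the row of increments of $\widetilde W$ over the intervals of $\pi$ after time $t$.

Let the mesh of $\pi_n$ tend to $0$, and let $t_n\in\pi_n$ tend to $t$. The corresponding rows form a Lindeberg array with profile $s\mapsto\Cov(\widetilde W_{s\vee t}-\widetilde W_t)$. By Theorem \ref{thm:clt}, $u^{\pi_n}_{t_n}$ converges uniformly to a map $u_t$ which depends only on $t$. Since this holds for all such sequences, a diagonal argument shows that $t\mapsto u_t$ is continuous in the uniform metric. Compactness of $[0,1]$ then gives
\[
\max_{t\in\pi}\,\sup_x\,\dist\big(u_t^\pi(x),u_t(x)\big)\to0.
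\]
So $X_t=u_t(\widetilde W_t)$ has the required convergence property.

For any two terminal values, \eqref{eq:sub} and Doob's inequality give
\begin{equation}\label{eq:doob}
\mathbb P\Big[\max_{t\in\pi}\Psi(X^\pi_t,X'^{\pi}_t)>\lambda\Big]\le\lambda^{-1}\,\E\Psi(Y,Y'),
\end{equation}
whatever the partition. By Lemma \ref{lem:dense}, a general $Y$ is the limit in $L^\alpha$ of variables $Y^j$ of the special form above. Apply \eqref{eq:doob} to $Y^j$ and $Y^l$, and let the mesh vanish. This shows that the continuous processes $X^j$ are Cauchy, uniformly in probability. Let $X$ be their limit. Applying \eqref{eq:doob} to $Y$ and $Y^j$ now proves the convergence for $Y$. Uniqueness is immediate.

For the remaining assertions, use partitions containing the times in question. The variables $\Psi(X_t^\pi,\origin)$ are bounded by $\E[\Psi(Y,\origin)\mid\mathcal F_t]$, so they are uniformly integrable, and $X^\pi_t\to X_t$ in $L^\alpha$. The discrete submartingale inequalities therefore pass to the limit. Finally \eqref{eq:doob}, applied on $[0,t]$ to $X_t^\pi$ and $X_t$, gives the assertion about restrictions.
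\end{proof}

\begin{corollary}[Invariance principle]
Let $\xi^n$ be a Lindeberg array with profile $A(t)=tI$, for times $0<t_1^n<\dots<t^n_{m_n}=1$. Let $S^n$ be the polygonal path which starts at $0$ and passes through the partial sums at these times. Let $F:C([0,1];\R^k)\to\X$ be bounded and continuous. Then the iterated Fr\'echet mean of $F(S^n)$, with the summands revealed in order, converges to the initial value of the martingale with terminal value $F(W)$.
\end{corollary}

\begin{proof}
Suppose first that $F(\omega)=f(\omega_{s_1},\dots,\omega_{s_l})$, with $f$ periodic and Lipschitz. The vector $(S^n_{s_1},\dots,S^n_{s_l})$ is a sum of terms $(c_{i1}\xi^n_i,\dots,c_{il}\xi^n_i)$, with deterministic coefficients in $[0,1]$. These terms form a Lindeberg array with profile $\Cov(\widetilde W_t)$, so Theorem \ref{thm:clt} applies.

In general, use Lemma \ref{lem:dense} to choose $F'$ of this form with $\E\Psi(F(W),F'(W))$ small. By Donsker's theorem for Lindeberg arrays, $\E\Psi(F(S^n),F'(S^n))$ converges to this quantity. Now use \eqref{eq:sub} and Theorem \ref{thm:mart}.
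\end{proof}

\section{Harmonic maps}\label{sec:harm}

Let $\mathbb M$ be a closed connected Riemannian manifold of dimension $k$, with heat kernel $p_\delta$ for $\frac12\Delta$. Its Brownian motion $B$ can be driven by $W$, using the frame bundle. For bounded Borel $f:\mathbb M\to\X$, let $P_\delta f(x)$ be the Fr\'echet mean of $f(B_\delta)$ when $B_0=x$. By Theorem \ref{thm:mart} and the Markov property, the limit
\[
U_tf(x)=\lim P_{\delta_1}\cdots P_{\delta_m}f(x)\qquad\Big(\sum_i\delta_i=t,\quad\max_i\delta_i\to0\Big)
\]
exists for every $x$. Thus the semigroup of Sturm (2005) needs neither compactness of the target nor a choice of subsequence, and it is defined in case (R) too.

For the rest of this section $\X$ is a Hadamard space, and $D$ is the metric of $L^2(\mathbb M;\X)$. Let $\ell_w(s)^2$ be the average of $\dist(w(x),w(\exp_xsv))^2$ over the unit tangent bundle. The geodesic flow preserves Liouville measure, so $\ell_w$ is subadditive. The Korevaar--Schoen energy, normalized to be the average of $|\nabla w|^2$, is
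\[
E(w)=k\lim_{s\downarrow0}\ell_w(s)^2/s^2=k\sup_{s>0}\ell_w(s)^2/s^2.
\]
It is convex and lower semicontinuous. The \emph{harmonic map flow} $\Gamma_t$ of Jost (1998) and Mayer (1998) is the gradient flow of $E/4$. For $f$ of finite energy, $\Gamma_tf$ is the only continuous curve starting from $f$ such that
\begin{equation}\label{eq:evi}
D(\Gamma_tf,w)^2-D(\Gamma_sf,w)^2\le\frac12\int_s^t\big(E(w)-E(\Gamma_rf)\big)\,dr
\end{equation}
for all $s<t$ and all $w$ of finite energy (Muratori and Savar\'e, 2020).

\begin{theorem}\label{thm:flow}
For every Lipschitz map $f:\mathbb M\to\X$ we have $U_tf=\Gamma_tf$.
\end{theorem}

\begin{proof}
Put $u^j=P_\delta^jf$. If the Ricci curvature is at least $\kappa$, then the heat kernel is Lipschitz for the $1$-Wasserstein distance, with constant $\exp(-\kappa\delta/2)$ (von Renesse and Sturm, 2005). By \eqref{eq:psi},
\begin{equation}\label{eq:ric}
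\Lip(u^j)\le\exp(-\kappa j\delta/2)\Lip(f).
\end{equation}
In particular $D(u^i,u^j)\le C(|i-j|\delta)^{1/2}$ on bounded time intervals. Hence $t\mapsto U_tf$ is continuous, and $u^{\lfloor t/\delta\rfloor}\to U_tf$ uniformly on $\mathbb M$.

Let $J(u,w)$ be the average over $x$ of $\int\dist(u(x),w(y))^2p_\delta(x,y)\,dy$. In normal coordinates the heat kernel is asymptotically Gaussian at scale $\sqrt\delta$, and it has a Gaussian upper bound. Together with $\ell_w(s)^2\le s^2E(w)/k$ and \eqref{eq:subadd}, this gives
\begin{equation}\label{eq:gamma}
\limsup_{\delta\to0}\frac{J(w,w)}\delta\le E(w),\qquad\liminf_{\delta\to0}\frac{J(u^{\lfloor t/\delta\rfloor},u^{\lfloor t/\delta\rfloor})}\delta\ge E(U_tf).
\end{equation}

We claim that $D(f,P_\delta f)=o(\sqrt\delta)$. By Kirchheim (1994), for almost every $x$ there is a seminorm on $T_x\mathbb M$ such that
\[
\dist\big(f(\exp_xv),f(\exp_xv')\big)=\|v-v'\|+o(|v|+|v'|).
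\]
Let $b=P_\delta f(x)$, so that $\dist(b,f(x))=O(\sqrt\delta)$. If $|v|=O(\sqrt\delta)$, then by \eqref{eq:cn} the point $f(x)$ is within $o(\sqrt\delta)$ of the midpoint of the two points $f(\exp_x(\pm v))$. By \eqref{eq:cn} again,
\[
\tfrac12\sum_\pm\dist\big(b,f(\exp_x(\pm v))\big)^2\ge\dist(b,f(x))^2+\|v\|^2-o(\delta).
\]
Integrate against the heat kernel, which is asymptotically symmetric in $v$:
\[
\E\dist(b,f(B_\delta))^2\ge\dist(b,f(x))^2+\E\dist(f(x),f(B_\delta))^2-o(\delta).
\]
Minimality of $b$ forces $\dist(b,f(x))=o(\sqrt\delta)$, and the claim follows by dominated convergence. Since $P_\delta$ is a contraction for $D$, we get $D(u^j,u^{j+1})=o(\sqrt\delta)$ uniformly in $j$.

Now \eqref{eq:var}, \eqref{eq:quad} and the symmetry of $p_\delta$ give
\[
D(u^{j+1},w)^2+J(u^{j+1},u^j)\le J(w,u^j)\le D(u^j,w)^2+\tfrac12J(u^j,u^j)+\tfrac12J(w,w).
\]
By \eqref{eq:ric}, $J(u^j,u^j)=O(\delta)$. So the claim and Minkowski's inequality show that $J(u^{j+1},u^j)\ge J(u^j,u^j)-o(\delta)$. Therefore
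\[
D(u^{j+1},w)^2-D(u^j,w)^2\le\tfrac12J(w,w)-\tfrac12J(u^j,u^j)+o(\delta).
\]
Sum over $j$, and use \eqref{eq:gamma} and Fatou's lemma. The curve $U_tf$ then satisfies \eqref{eq:evi}.
\end{proof}

Both $U_t$ and $\Gamma_t$ are contractions of $L^2(\mathbb M;\X)$, so by density they agree on the whole space. Inequality \eqref{eq:ric} also yields the Eells--Sampson bound $\Lip(\Gamma_tf)\le\exp(-\kappa t/2)\Lip(f)$.

We end with three special cases.

First, let $\xi_1,\xi_2,\dots$ be independent, identically distributed and centred, with identity covariance. Let $f$ be a Lipschitz map from a flat torus to a Hadamard space. Theorems \ref{thm:clt} and \ref{thm:flow} together give
\[
\big(P_{\xi_1/\sqrt n}\big)^{\lfloor nt\rfloor}f\longrightarrow\Gamma_tf\qquad\text{uniformly.}
\]
So the harmonic map flow plays the part of the normal distribution for iterated means.

Secondly, take $k=1$ and $\xi_1=\pm1$. The operator then replaces each point of a closed curve by the midpoint of its two neighbours at parameter distance $n^{-1/2}$. Repeating this $\lfloor nt\rfloor$ times approximates the heat flow of the curve, in any Hadamard space. This is the nonlinear form of the theorem of de Moivre and Laplace.

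Thirdly, Theorem \ref{thm:mart} applies to separable $\R$-trees, Euclidean buildings, spaces of phylogenetic trees and infinite-dimensional spaces of maps. It also applies to balls of radius less than $\pi/2$ in spherical buildings. There, as in case (R) generally, the energy need not be convex, so the construction of Jost and Mayer is unavailable, while the iterated means still converge.

\end{document}
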